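\documentclass[a4paper,12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{titlesec}
\titleformat{\section}[hang]{\large\bfseries}{\thesection.}{0.5ex}{}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection.}{0.5ex}{}
\numberwithin{equation}{section}
\newtheorem{thrm}{\scshape Theorem}
\newtheorem{lemma}[thrm]{\scshape Lemma}
\newtheorem{remark}[thrm]{\scshape Remark}
\newtheorem{condition}[thrm]{\scshape Condition}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\bv}{\mathbf v}

\title{High-frequency homogenization of nonstationary\\ periodic equations in a bounded domain}
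\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $A_\eps=-\operatorname{div}g(x/\eps)\nabla+\eps^{-2}V(x/\eps)$ be an elliptic operator with bounded periodic coefficients and the Dirichlet condition in a bounded domain of $\R^d$, $d\ge2$. For the Schr\"odinger and hyperbolic equations with a modulated Bloch wave as initial data, we find the limit of the intensity of the solution as $\eps\to0$, after any number of reflections. The limit is governed by a random billiard whose transition probabilities come from a scattering problem in a half-space. The result holds for almost every smooth domain, in the mean with respect to the quasimomentum. Apart from ellipticity and boundedness, we only assume that the Fermi surfaces contain no line segments; for $g=\mathbf 1$ this is so for every potential and all energies. The key step is that the scattering operator of a periodic half-space is unitary for every irrational normal and almost every position of the boundary.
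\end{abstract}

\section{Introduction}

\subsection{Periodic homogenization.}
Homogenization theory replaces a medium with a small period $\eps$ by a model that no longer contains $\eps$; see \cite{BLP}. A standard object is the operator
\begin{equation}\label{Aeps}
A_\eps=-\operatorname{div}g(x/\eps)\nabla+\eps^{-2}V(x/\eps)
\end{equation}
with $\Z^d$-periodic $g$ and $V$. Waves much longer than $\eps$ are governed by the bottom of the spectrum of $A=A_1$. This is the basis of the spectral approach of Birman and Suslina \cite{BSu}. For the wave equation in a bounded domain, convergence rates were found by Lin and Shen \cite{LS}. Their uniform boundary estimates have recently been extended to eigenvalues of order $\eps^{-1}$ in \cite{GWW} and $\eps^{-4/3}$ in \cite{HZ}. In these works the wavelength is still much larger than the period.

\subsection{High-frequency homogenization.}
At energies of order $\eps^{-2}$ the wavelength is comparable to the period, and solutions are modulated Bloch waves. Effective equations for the envelope near a band edge were derived in \cite{B,APi,CKP}. Dorodnyi proved sharp error estimates for the Schr\"odinger and hyperbolic equations on the line \cite{D1}, and then treated the Schr\"odinger equation in $\R^d$ \cite{D2}. The nondegeneracy of band edges, often assumed in this theory, is now known to be generic \cite{TY}. Inside a band, the intensity of a wave is transported with the group velocity; see \cite{G,MMP,GMMP,APR}. These papers do not describe what happens when a Bloch wave meets a boundary.

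\subsection{Reflection at the boundary.}
For coefficients that do not oscillate, the limit intensity follows the billiard flow \cite{GL}. At an interface it splits between two rays, provided that incoming rays do not interfere \cite{Mi}; see also \cite{JSS}. For an oscillating density, Lebeau \cite{Le} used Bloch waves and defect measures to prove an interior observability inequality at frequencies below $c/\eps$.

To compute the limit in a periodic medium, one has to solve a scattering problem in the tangent half-space at each boundary point. If the normal is rational, this problem is periodic along the boundary and is well understood \cite{DS,FJ}. On a curved boundary, however, almost all normals are irrational. The problem is then only quasiperiodic, and a single incident wave is in general coupled to infinitely many propagating waves. The usual compactness arguments are not available, and it is not even clear that the whole wave comes back from the surface. Irrational half-spaces have been studied for static boundary layers \cite{GVM}, for waves with absorption \cite{AFJ}, and for approximate edge states \cite{AW}. For lattice models with surface potentials, see \cite{JL}. We are not aware of an earlier derivation of the reflection law for Bloch waves at a curved boundary.

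\subsection{Main results.}
Let $A_\eps$ be operator \eqref{Aeps} in a smooth bounded domain $\cO\subset\R^d$, $d\ge 2$, with the Dirichlet condition. We consider the equations
\begin{equation}\label{eqs}
i\partial_tu_\eps=\eps A_\eps u_\eps\qquad\text{and}\qquad i\partial_tu_\eps=A_\eps^{1/2}u_\eps .
\end{equation}
The first is the Schr\"odinger equation on the time scale on which a wave crosses $\cO$. Solutions of the second satisfy $\partial_t^2u_\eps=-A_\eps u_\eps$. The initial data are
\begin{equation}\label{data}
u^p_\eps(x,0)=f(x)\,e_p(x/\eps),\qquad f\in L_2(\cO),
\end{equation}
where $p=(k,\lambda)$ and $e_p$ is a normalized Bloch wave with quasimomentum $k$ and energy $\lambda$. Let $v(p)$ be its group velocity. In the introduction only, assume that $\lambda$ is a simple Bloch eigenvalue for almost every $p$.

The effective model is a \emph{random billiard} $(X_t,p_t)$. A particle moves with velocity $v(p)$ until it reaches a boundary point, with inner normal $n$. There it jumps, with probability $|S_n(p',p)|^2$, to one of the countably many states $p'=(k',\lambda)$ such that
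\[
k'-k\in\R n+2\pi\Z^d,\qquad n\cdot v(p')>0.
\]
Here $S_n$ is the scattering matrix of the half-space with normal $n$. We work in a bounded interval of energies in which the Fermi surfaces contain no line segments, and prove three statements.

\begin{enumerate}
\item For every irrational $n$ the matrix $S_n$ is unitary (Theorem~\ref{unitary}). No Diophantine, smallness or smoothness assumption is needed.
\item If $\cO$ satisfies a nonperiodicity condition (Condition~\ref{condO}), then for every $t\ge0$ and $a\in C(\overline\cO)$
\begin{equation}\label{intro_main}
\int\Bigl|\int_\cO a(x)|u_\eps^p(x,t)|^2dx-\int_\cO|f(x)|^2\,\mathbb E_{x,p}\,a(X_t)\,dx\Bigr|\,dp\longrightarrow0,\qquad\eps\to0 .
\end{equation}
The joint distribution of position and quasimomentum converges as well (Theorem~\ref{main}).
\item Almost every smooth domain satisfies this condition (Theorem~\ref{generic}).
\end{enumerate}

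The reason for unitarity is that a boundary layer holds only finitely many states per unit area, so it cannot absorb a steady flux. This is a quantum version of Schwarzschild's capture theorem in mechanics. To implement it we use the trace per unit area, familiar from the theory of edge currents \cite{KRS}, and matrices on a measured equivalence relation \cite{FM}. The use of bounded mixed states in this context goes back to \cite{MMP}. The observation that mutually singular incoming measures do not interfere is taken from \cite{Mi}. We apply it to measures that record the \emph{initial} quasimomentum of a wave. The genericity argument is in the spirit of \cite{PS}.

\subsection{Notation.}
We put $\Omega=[0,1)^d$, $\mathbb T=\R^d/2\pi\Z^d$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. The indicator of a set $Z$ is $1_Z$. For $m\in\Z^d$ let $(T_mu)(y)=u(y+m)$. An operator is \emph{periodic} if it commutes with all $T_m$. An integral operator and its kernel are denoted by the same letter. The subscript in $C_0$ and $C_0^\infty$ means compact support. A unit vector is \emph{irrational} if it is not a multiple of an integer vector. Surface measure is denoted by $d\sigma$.

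\section{The operator $A$}

Let $g$ be a measurable $\Z^d$-periodic real symmetric matrix with $0<c_0\le g\le c_1$, and let $V$ be real, bounded and $\Z^d$-periodic. The operator $A=-\operatorname{div}g\nabla+V$ is defined by its quadratic form on $H^1(\R^d)$. We normalize $V$ so that $\inf\spec A=0$. For an open set $D$, the same form on $H^1_0(D)$ defines an operator $A_D\ge0$. If $\chi\in C_0^\infty(\R)$, we extend $\chi(A_D)$ by zero to $L_2(\R^d)$. Then $T_m\chi(A_D)T_m^*=\chi(A_{D-m})$.

Let $\cK$ be the algebra of operators whose kernels are $O(\langle y-y'\rangle^{-N})$ for every $N$.

\begin{lemma}\label{kernel}
Let $\chi\in C_0^\infty(\R)$ and $N>0$. With $C$ independent of $D$, we have
\begin{align*}
|\chi(A_D)(y,y')|&\le C\langle y-y'\rangle^{-N},\\
|\chi(A_D)(y,y')-\chi(A)(y,y')|&\le C\langle y-y'\rangle^{-N}\langle\operatorname{dist}(y,\R^d\setminus D)\rangle^{-N}.
\end{align*}
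\end{lemma}

\begin{proof}
We use the method of \cite{CGT}. Nash's inequality gives $\|e^{-\tau A_D}\|_{L_2\to L_\infty}\le C\tau^{-d/4}$ for $\tau\le1$; see \cite[Chapter 2]{Da}. Hence $(A_D+1)^{-d}$ is bounded from $L_2$ to $L_\infty$, and the kernel of any function $X(A_D^{1/2})$ is bounded by $C\sup\langle z\rangle^{4d}|X(z)|$.

Take $X(z)=\chi(z^2)$. For $R\ge1$, a smooth truncation of its Fourier transform to $[-R,R]$ gives an even function $X_R$ with $|X-X_R|\le C_MR^{-M}\langle z\rangle^{-M}$ for every $M$. The operators $\cos(\tau A_D^{1/2})$ propagate with speed at most $c=c_1^{1/2}$; see \cite{Si}. So the kernel of $X_R(A_D^{1/2})$ vanishes for $|y-y'|>cR$, and it coincides with the kernel of $X_R(A^{1/2})$ if $\operatorname{dist}(y,\R^d\setminus D)>cR$. This gives decay of any order in each of the two distances. The geometric mean of the two bounds gives the second estimate.
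\end{proof}

\begin{lemma}\label{mosco}
Let $D$ be a half-space or $\R^d$. Suppose that each compact subset of $D$ lies in $D_j$, and each compact subset of $\R^d\setminus\overline D$ is disjoint from $D_j$, for large $j$. Then $\chi(A_{D_j})\to\chi(A_D)$ strongly.
\end{lemma}

\begin{proof}
For $\psi\in L_2(\R^d)$, the functions $u_j=(A_{D_j}+1)^{-1}\psi$, extended by zero, are bounded in $H^1(\R^d)$. Any weak limit vanishes outside $D$, hence lies in $H_0^1(D)$, and it solves the equation in $D$. So it equals $u=(A_D+1)^{-1}\psi$. The energies $(\psi,u_j)$ converge to $(\psi,u)$, so the convergence is strong. Finally, $\chi(A_{D_j})$ is a fixed continuous function of the resolvent.
\end{proof}

Let $0\le\chi\le1$. We call an operator $\rho$ a \emph{$\chi$-state in $D$} if $0\le\rho\le1$ and $\rho=\chi(A_D)\rho\,\chi(A_D)$. By Lemma~\ref{kernel}, its kernel is bounded by a constant independent of $\rho$ and $D$. For a bounded kernel $\rho$ and an integrable kernel $B$ put
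\begin{equation}\label{pair}
\langle\rho,B\rangle=\iint\rho(y,y')B(y',y)\,dy\,dy' .
\end{equation}
For a $\chi$-state this equals $\Tr\bigl(\rho\,\chi(A_D)B\chi(A_D)\bigr)$. If operators with uniformly bounded kernels converge weakly, then the pairings \eqref{pair} converge too.

\section{Spectral decomposition of the operator $A$}

For $k\in\mathbb T$, let $A(k)$ be the operator in $L_2(\Omega)$ given by the same expression as $A$ on functions with $e(y+m)=e^{ik\cdot m}e(y)$. Its spectrum is discrete. After conjugation by $e^{ik\cdot y}$ it depends analytically on $k$.

Fix a bounded open interval $I$ with $\overline I\subset(0,\infty)$. Let $\fB$ be the set of points $p=(k,\lambda)$, $\lambda\in I\cap\spec A(k)$, near which the set $\{(k',\lambda'):\lambda'\in\spec A(k')\}$ is the graph of a single analytic function $E$. Locally the eigenvalues are the roots of a polynomial with analytic coefficients, and the number of distinct roots is maximal outside a proper analytic subset. Hence for almost every $k$ all eigenvalues in $I$ give points of $\fB$. The set $\fB$ is an analytic manifold with local coordinate $k$ and finite measure $dp=(2\pi)^{-d}dk$.

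Let $\cV_p=\operatorname{Ker}(A(k)-\lambda)$ be the space of Bloch waves, with the norm of $L_2(\Omega)$. We allow $\dim\cV_p>1$. The dimensions are bounded, and the unit vectors of all $\cV_p$ are uniformly bounded functions on $\R^d$. By Floquet--Bloch theory, the map $\psi\mapsto\int\psi(p)\,dp$ identifies the space $L_2(\fB)$ of fields $\psi(p)\in\cV_p$ with the spectral subspace of $A$ for $I$. A bounded field of operators $F(p)$ in $\cV_p$ defines a \emph{multiplier} $[F]$, which we extend by zero to $L_2(\R^d)$. If $F$ is smooth and compactly supported in $\fB$, then $[F]\in\cK$, by integration by parts in $k$ and Lemma~\ref{kernel}.

Fix a real function $h\in C_0^\infty(\R)$. We require that on $I$ it equals $\lambda$ for the first equation in \eqref{eqs} and $\lambda^{1/2}$ for the second. Put
\[
G=h(A),\qquad \bv=i[G,y],\qquad v(p)=\nabla_k\,h(E(k)).
\]
The operator $G$ and the components of $\bv$ are periodic and belong to $\cK$. The function $v$ is bounded and analytic on $\fB$. We shall use two facts.

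\begin{enumerate}
\item[$1^\circ$.] Let $\chi\in C_0^\infty(I)$. A bounded periodic operator $\rho=\chi(A)\rho\chi(A)$ that commutes with $G$ is a multiplier. Indeed, $h$ is injective on $I$.
\item[$2^\circ$.] Let $B\in\cK$ be periodic, and let $B(p)$ be its compression to $\cV_p$. Then
\begin{equation}\label{tpv}
\langle[F],1_\Omega B\rangle=\int_\fB\Tr F(p)B(p)\,dp .
\end{equation}
This follows by writing the kernel of $[F]$ as an integral of Bloch waves. Since $e^{-ik\cdot y}\bv e^{ik\cdot y}=\nabla_k(e^{-ik\cdot y}Ge^{ik\cdot y})$, first-order perturbation theory shows that $\bv(p)$ is the scalar $v(p)$.
\end{enumerate}

The following condition is assumed from now on.

\begin{condition}\label{condA}
For $\lambda\in I$, the Fermi surface $\{k\in\R^d:\lambda\in\spec A(k)\}$ contains no line segment.
\end{condition}

By analyticity, it implies that for every unit vector $n$ we have $n\cdot v\ne0$ almost everywhere on $\fB$. For the same reason, the second fundamental form of the level surfaces of $E$ is nonzero almost everywhere.

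\begin{remark}\label{examples}\upshape
(a) For arbitrary $g$ and $V$, Condition~\ref{condA} holds if $I\subset(0,\lambda_0)$ with $\lambda_0=\lambda_0(g,V)>0$. Indeed, the bottom of the spectrum is a unique, simple and nondegenerate minimum of the first band function \cite{BSu}, so the nearby level surfaces are strictly convex.

(b) If $g=\mathbf 1$, it holds for every $V$ and every $I$, by the argument of Thomas \cite{Th}. By the analytic Fredholm theorem, a Fermi surface containing a segment contains a line. Being closed and periodic, it then contains a line $k+\R l$ with $l\in\Z^d\setminus\{0\}$. We may assume that $k\cdot l=\pi$. For $\kappa=k+i\tau l$ we have $|\operatorname{Im}(\kappa+2\pi m)^2|\ge2\pi|\tau|$ for all $m\in\Z^d$. So $(-i\nabla+\kappa)^2+V-\lambda$ is invertible on periodic functions for large $\tau$. This contradicts the analytic Fredholm theorem.
\end{remark}

\section{A half-space}

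In this section $n$ is a fixed irrational unit vector. For $s\in\R$ put
\[
\Pi_s=\{y:n\cdot y>-s\},\qquad H_s=A_{\Pi_s},\qquad G_s=h(H_s),\qquad\fB^\pm=\{p\in\fB:\pm n\cdot v(p)>0\}.
\]
Waves in $\fB^-$ move towards the boundary, and waves in $\fB^+$ move away from it. A bounded weakly measurable family of operators $B_s$ is \emph{covariant} if $T_mB_sT_m^*=B_{s+n\cdot m}$ for all $m$ and almost all $s$. The family $G_s$ is an example.

Fix $\alpha\in C_0^\infty(1,2)$ with $\alpha\ge0$ and $\int\alpha=1$, and put
\[
\zeta(r)=\int_{-\infty}^r\alpha(s)\,ds,\qquad M_LB=\int L^{-1}\alpha(s/L)B_s\,ds .
\]

\subsection{Wave operators.}
We begin with an application of Cook's method.

\begin{lemma}\label{wave}
The limits $W_s^\pm\psi=\lim_{t\to\pm\infty}e^{itG_s}e^{-itG}\psi$ exist for $\psi\in L_2(\fB^\pm)$. The operators $W_s^\pm$ are isometric and covariant, and $\chi(H_s)W_s^\pm=W_s^\pm\chi(A)$ for $\chi\in C_0^\infty(\R)$. Moreover, $W_s^\pm\psi\to\psi$ as $s\to+\infty$.
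\end{lemma}

\begin{proof}
Consider the sign $+$. By density and covariance we may assume that $s\ge0$ and that $\psi$ is smooth with compact support, on which $n\cdot v\ge2c>0$. If $t\ge0$ and $n\cdot y\le ct-s/2$, then $|y-tv(p)|\ge c'(t+s+|y|)$ on this support. Integration by parts in $k$ shows that the norm of $e^{-itG}\psi$ in this region is $O((1+t+s)^{-N})$. The complementary region lies at distance $ct+s/2$ from $\partial\Pi_s$. Hence Lemma~\ref{kernel} gives
\[
\|(\chi(H_s)-\chi(A))e^{-itG}\psi\|\le C(1+t+s)^{-2}.
\]
With $\chi=h$, this proves that the limit exists and that $\|W_s^+\psi-\psi\|\le C(1+s)^{-1}$. With general $\chi$, it proves the intertwining relation.
\end{proof}

The \emph{scattering operator} is $S_s=(W_s^+)^*W_s^-\colon L_2(\fB^-)\to L_2(\fB^+)$.

\subsection{Covariant families as matrices.}
For $p,p'\in\fB^+\cup\fB^-$ write $p\sim p'$ if $\lambda=\lambda'$ and $k'=k+\xi n$ in $\mathbb T$ for some $\xi\in\R$. The equivalence classes $\fc$ are at most countable. Put $\fc^\pm=\fc\cap\fB^\pm$. ``Almost every class'' means the class of almost every point.

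The tangential part of $k$ and $h(\lambda)$ are local coordinates on $\fB^\pm$. In these coordinates the relation is a countable union of graphs of translations, and $|n\cdot v|\,dp$ is a constant multiple of Lebesgue measure. Therefore, for measurable $\Phi\ge0$,
\begin{equation}\label{mtp}
\int\sum_{p'\sim p}\Phi(p,p')\,|n\cdot v(p)|\,dp=\int\sum_{p'\sim p}\Phi(p',p)\,|n\cdot v(p)|\,dp .
\end{equation}

\begin{lemma}\label{matrix}
To each covariant family $B_s$ in $L_2(\fB)$ commuting with $G$ there corresponds a measurable matrix $B(p,p')\colon\cV_{p'}\to\cV_p$, $p\sim p'$. For almost every class it acts in $\bigoplus_{p\in\fc}\cV_p$ with norm at most $\sup_s\|B_s\|$. Up to null sets, this correspondence is an injective $*$-homomorphism, and it takes a multiplier $[F]$ to the diagonal matrix $F(p)$. Moreover,
\begin{equation}\label{mean}
M_LB\to[B(p,p)]\quad\text{weakly as }L\to\infty .
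\end{equation}
\end{lemma}

\begin{proof}
Consider $\mathbf B=\int^\oplus B_s\,ds$ in $L_2(\R\times\fB)$, and apply the Fourier transform $s\to\xi$. By covariance, $\mathbf B$ commutes with the maps $\Psi(s)\mapsto T_m\Psi(s-n\cdot m)$. These become multiplications by $e^{i(k-\xi n)\cdot m}$. So $\mathbf B$ commutes with all bounded functions of
\[
\pi(\xi,p)=(k-\xi n,\,h(\lambda))\in\mathbb T\times\R .
\]
On $\R\times(\fB^+\cup\fB^-)$, which has full measure, $\pi$ is a local diffeomorphism with Jacobian $|n\cdot v|$. Hence multiplication by $|n\cdot v|^{-1/2}$ identifies our space with the direct integral of the $\ell_2$-spaces on the fibres of $\pi$. The operator $\mathbf B$ is decomposable, so it is given by a matrix on each fibre. Since $n$ is irrational, $(\xi,p)\mapsto p$ maps a nonempty fibre bijectively onto a class. Since $\mathbf B$ commutes with translations in $\xi$, the entries depend only on $p$ and $p'$. This proves everything except \eqref{mean}.

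Let $\gamma\in L_2(\R)$ have a compactly supported Fourier transform, and put $\gamma_L(s)=L^{-1/2}\gamma(s/L)$. Let $\psi$ be supported in a compact set $K\subset\fB^+\cup\fB^-$. The transform of $\gamma_L\psi$ is supported in $\{|\xi|\le C/L\}\times K$. The local diffeomorphism $\pi$ is injective on $\{0\}\times K$, hence on this set for large $L$. Then only diagonal entries contribute, and
\[
\int|\gamma_L(s)|^2(B_s\psi,\psi)\,ds=\|\gamma\|^2\int(B(p,p)\psi(p),\psi(p))\,dp .
\]
Such $\psi$ are dense, and such $\gamma$ approximate $\alpha^{1/2}$ in $L_2$. This gives \eqref{mean}.
\end{proof}

The entries are densities of the matrix coefficients of $\mathbf B$ on local sheets of $\pi$. So if $n$ and $B_s$ depend measurably on parameters, the entries can be chosen jointly measurable, and we always do so. This applies to $S_s$, because $G_s$ is strongly continuous in $(n,s)$ by Lemma~\ref{mosco}. We denote the matrix of $S_s$ by $S(p',p)=S_n(p',p)$.

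\subsection{Stationary states.}
A \emph{stationary state} is a covariant family $\rho_s$ of $\chi$-states in $\Pi_s$, with some $\chi\in C_0^\infty(I)$, such that $\rho_s$ commutes with $G_s$. Lemma~\ref{matrix} applies to the families $\rho_s^\pm=(W_s^\pm)^*\rho_sW_s^\pm$. The \emph{far field} of $\rho$ is defined by
\[
F(p)=\rho^\pm(p,p),\qquad p\in\fB^\pm .
\]

\begin{lemma}\label{far}
For a stationary state, $M_L\rho\to[F]$ weakly as $L\to\infty$, and
\begin{equation}\label{zero}
\int_\fB\Tr F(p)\;n\cdot v(p)\,dp=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\overline\rho$ be a weak limit point of $M_L\rho$. It is periodic, since $T_m(M_L\rho)T_m^*-M_L\rho=O(L^{-1})$. As $s\to+\infty$, we have $G_s\to G$ and $\chi(H_s)\to\chi(A)$ strongly. So $\overline\rho$ is a multiplier by $1^\circ$. For $\psi\in L_2(\fB^\pm)$, Lemma~\ref{wave} gives $(\rho_s\psi,\psi)-(\rho_s^\pm\psi,\psi)\to0$ as $s\to+\infty$. Hence $\overline\rho=[F]$ by \eqref{mean}.

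To prove \eqref{zero}, put $J_s(y,y')=i\rho_s(y,y')G_s(y',y)$. If $\varphi$ is bounded and compactly supported, then $\chi(H_s)\varphi\chi(H_s)$ is of trace class. Since $\rho_s$ commutes with $G_s$,
\[
0=\langle\rho_s,i[G_s,\varphi]\rangle=\iint J_s(y,y')(\varphi(y)-\varphi(y'))\,dy\,dy' .
\]
Take $\varphi(y)=1_\Omega(y)\,\theta(s+n\cdot y)$ with $\theta(r)=1-\zeta(r/L)$, and integrate over $s\in\R$. Both terms converge absolutely, because $J_s$ decays rapidly in $y-y'$ and vanishes unless $y,y'\in\Pi_s$. In the first term, split the $y'$-integral into the cells $m+\Omega$ and use $J_s(y+m,y'+m)=J_{s+n\cdot m}(y,y')$. This moves the restriction to $\Omega$ from $y$ to $y'$. We obtain
\[
\int_\R ds\int_\Omega dy'\int_{\R^d}J_s(y,y')\bigl(\theta(s+n\cdot y)-\theta(s+n\cdot y')\bigr)dy=0 .
\]
The bracket equals $-L^{-1}\alpha(s/L)\,n\cdot(y-y')$, up to an error whose $L_1$-norm in $s$ is $O(L^{-1}\langle y-y'\rangle^2)$. For $s\ge L$ we may replace $G_s$ by $G$, by Lemma~\ref{kernel}. Thus $\langle M_L\rho,1_\Omega\,n\cdot\bv\rangle=O(L^{-1})$. Letting $L\to\infty$ and using \eqref{tpv}, we get \eqref{zero}.
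\end{proof}

\begin{thrm}\label{unitary}
Suppose that Condition~\textup{\ref{condA}} holds and that $n$ is irrational. Then, for almost every $s$, $\Ran W_s^+=\Ran W_s^-$ and $S_s$ is unitary. For almost every class, the matrix $S$ is a unitary map of $\bigoplus_{\fc^-}\cV_p$ onto $\bigoplus_{\fc^+}\cV_p$. Every stationary state satisfies
\begin{equation}\label{inout}
\rho^+=S\rho^-S^* .
\end{equation}
\end{thrm}

\begin{proof}
Let $\chi_0\in C_0^\infty(I)$, $0\le\chi_0\le1$. By Lemma~\ref{wave}, both $\chi_0(H_s)$ and $W_s^-\chi_0(A)(W_s^-)^*$ are stationary states. The far field of the first is $\chi_0(\lambda)$. The far field of the second is $\chi_0(\lambda)$ on $\fB^-$ and $\chi_0(\lambda)(SS^*)(p,p)$ on $\fB^+$. Subtracting the two identities \eqref{zero}, we find
\[
\int_{\fB^+}\chi_0(\lambda)\Tr(1-SS^*)(p,p)\;n\cdot v(p)\,dp=0 .
\]
So the nonnegative matrix $1-SS^*$ has zero diagonal, and therefore vanishes. Exchanging $+$ and $-$ gives $S^*S=1$. By Lemma~\ref{matrix}, $S_s$ is unitary for almost every $s$. Since $W_s^\pm$ are isometries, their ranges coincide and $W_s^+=W_s^-S_s^*$. This gives \eqref{inout}.
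\end{proof}

Let $R$ be any bounded measurable nonnegative matrix on the sets $\fc^-$. Apply \eqref{mtp} to the squared Hilbert--Schmidt norms of the entries of $SR^{1/2}$. Since $S^*S=1$, we obtain
\begin{equation}\label{flux}
\int_{\fB^+}\Tr(SRS^*)(p,p)\,|n\cdot v|\,dp=\int_{\fB^-}\Tr R(p,p)\,|n\cdot v|\,dp .
\end{equation}

\section{Auxiliary statements}

Let $\cO$ be a bounded domain with $C^\infty$ boundary. Let $\delta(x)$ be the signed distance to $\partial\cO$, positive in $\cO$, and let $n(x)=\nabla\delta(x)$ near $\partial\cO$. At a point $x\in\partial\cO$, the symbols $\fB^\pm$, $\sim$ and $S$ refer to the normal $n(x)$.

\subsection{Admissible domains.}
A \emph{broken line} of length $N$ consists of points $x_1,\dots,x_N\in\partial\cO$ and $p_0,\dots,p_N\in\fB$, all $p_i$ having the same energy, such that
\begin{equation}\label{broken}
\begin{gathered}
k_i=k_{i-1}+\xi_in(x_i),\quad\xi_i\ne0,\qquad n(x_i)\cdot v(p_{i-1})\ne0,\quad n(x_i)\cdot v(p_i)\ne0\qquad(1\le i\le N),\\
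x_{i+1}=x_i+t_iv(p_i),\quad t_i\ne0\qquad(1\le i<N).
\end{gathered}
\end{equation}
The $t_i$ may have either sign, and the segments need not lie in $\cO$. The line is \emph{closed} if $p_N=p_0$.

\begin{condition}\label{condO}
\textup{(a)} The normal $n(x)$ is irrational for almost every $x\in\partial\cO$.

\textup{(b)} The pairs $(x_i,p_i)$ that occur in closed broken lines form a null subset of $\partial\cO\times\fB$.
\end{condition}

Any smooth bounded domain can be written as $\{x\in U:\Phi(x)>0\}$. Here $U$ is a ball, $\Phi\in C^\infty(\overline U)$ is negative on $\partial U$, and $0$ is a regular value of $\Phi$. Put
\[
\Phi_c=\Phi+\sum_\mu c_\mu x^\mu,\quad|c_\mu|<\eta_\mu,\qquad\cO_c=\{x\in U:\Phi_c(x)>0\},
\]
where $\mu$ runs over all multi-indices. The numbers $\eta_\mu>0$ are taken so small that the series converges in $C^\infty(\overline U)$ and that $\Phi_c$ keeps the properties of $\Phi$.

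\begin{thrm}\label{generic}
Suppose that Condition~\textup{\ref{condA}} holds. Let the $c_\mu$ be independent and uniformly distributed. Then $\cO_c$ satisfies Condition~\textup{\ref{condO}} almost surely.
\end{thrm}

\begin{proof}
Fix $N$. By Fubini's theorem we may freeze the coefficients with $|\mu|>2N$. The remaining polynomials can have arbitrary values and gradients at any $N$ distinct points. The set $Y=\{(c,x):\Phi_c(x)=0\}$ is now a finite-dimensional manifold. The normal is a submersion of $Y$ into the sphere, and there are countably many rational directions. This proves (a).

Let $\mathcal L$ be the set of solutions $(c,x_i,p_i,\xi_i,t_i)$ of \eqref{broken} with $x_i\in\partial\cO_c$. By the transversality conditions in \eqref{broken}, the equations can be solved step by step in both directions by the implicit function theorem. So $\mathcal L$ is a manifold, and each of the maps to $(c,x_i,p_i)$ or $(c,x_i,p_{i-1})$ is a local diffeomorphism into $Y\times\fB$. It suffices to show that the closed lines form a null set in $\mathcal L$.

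We use the following variation. Suppose that $x_i,\dots,x_q$ are distinct. Keep $(x_i,p_{i-1})$ fixed. Vary $c$ so that the values of $\Phi_c$ at $x_i,\dots,x_q$ and its gradients at $x_i,\dots,x_{q-1}$ do not change, while $n(x_q)$ moves with an arbitrary velocity $\dot n\perp n(x_q)$. Then $x_i,\dots,x_q$ and $p_{i-1},\dots,p_{q-1}$ stay fixed, and
\[
\dot k_q=\xi_q\dot n+\dot\xi_q\,n(x_q).
\]
The map $\dot n\mapsto\dot k_q$ is injective. So its range is the whole tangent space to the level surface of $E$ at $p_q$.

First consider lines with a repeated vertex. Choose $x_i=x_{q+1}$ with $q-i$ minimal. Then $q>i$, and $x_i,\dots,x_q$ are distinct. Since $p_q$ is part of a coordinate system on $\mathcal L$, we may discard the null set where the second fundamental form vanishes at $p_q$. At the remaining points some variation turns the direction of $v(p_q)$. Hence the function $(x_i-x_q)\wedge v(p_q)$, which vanishes at these points, has a nonzero differential there. So lines with a repeated vertex form a null set.

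If all vertices are distinct, use the variation with $i=1$ and $q=N$. It shows that $k_N-k_0$ has a nonzero differential. So the closed lines form a null set.
\end{proof}

\subsection{The random billiard.}
From now on Condition~\ref{condO}(a) is assumed. A particle carries a position $x$, a point $p\in\fB$ and a unit vector $e\in\cV_p$. In $\cO$ it moves with velocity $v(p)$, keeping $p$ and $e$. When it reaches $x\in\partial\cO$ with $p\in\fc^-$, it jumps to
\begin{equation}\label{jump}
p'\in\fc^+,\quad e'=\frac{S(p',p)e}{\|S(p',p)e\|}\qquad\text{with probability}\quad\|S(p',p)e\|^2 .
\end{equation}
By Theorem~\ref{unitary}, these probabilities sum to one. If all $\cV_p$ are one-dimensional, the vector $e$ plays no role. Fix a measurable field of unit vectors $e_p\in\cV_p$. We write $\mathbb E_{x,p}$ for the expectation when the particle starts from $(x,p,e_p)$, and $X_t$, $k_t$ for its position and quasimomentum.

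By Sard's theorem, almost every chord of $\cO$ is transversal to $\partial\cO$ at both ends. Flight along chords preserves the measure $|n\cdot v|\,dt\,d\sigma\,dp$. By this and \eqref{mtp}, the points that can be joined to a null set by flights and jumps again form a null set. We discard such sets without further comment.

A bounded measurable field $F(t,x,p)$ on $(0,\infty)\times\cO\times\fB$, scalar or operator-valued, is \emph{transported} if it is constant along almost every free flight. Its values at $t=0$ and on $\partial\cO$ are defined by continuation along flights. A scalar transported field $\gamma$ satisfies
\begin{equation}\label{balance}
\iint\gamma(T,x,p)\,dx\,dp-\iint\gamma(0,x,p)\,dx\,dp=\int_0^T\!\!\int_{\partial\cO}\int_\fB\gamma\;n\cdot v\,dp\,d\sigma\,dt .
\end{equation}
The effective boundary condition is
\begin{equation}\label{bc}
F(t,x,p')=\sum_{p\in\fc^-}S(p',p)F(t,x,p)S(p',p)^*,\qquad x\in\partial\cO,\quad p'\in\fc^+ .
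\end{equation}
Let $P_e$ denote the orthogonal projection onto a unit vector $e$.

\begin{lemma}\label{billiard}
For almost every $(x,p)$, the particle almost surely makes finitely many reflections in finite time. Let $(x,p)$ be initially distributed with a bounded density $w\ge0$, and let $F(t,\cdot,\cdot)$ be the density at time $t$ weighted by $P_e$. Then $F$ is the unique Hermitian transported field that satisfies \eqref{bc} and $F(0,x,p)=w(x,p)P_{e_p}$.
\end{lemma}

\begin{proof}
Let $F^{(N)}$ count only the paths with at most $N$ reflections so far. These fields are transported and have the same initial value. The boundary values of $F^{(0)}$ on $\fB^+$ vanish. By \eqref{jump} and \eqref{mtp}, those of $F^{(N+1)}$ are given by the right-hand side of \eqref{bc} with $F^{(N)}$. Since $SS^*=1$, induction gives $0\le F^{(N)}\le\sup w$. The expected number of reflections before time $T$ is the incoming flux, so it is at most $CT$. This proves the first assertion, and $F=\lim F^{(N)}$ satisfies \eqref{bc}.

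Let $\Delta$ be the difference of two solutions, and put $\gamma=\Tr|\Delta|$. Let $R$ be the diagonal matrix $|\Delta|$ on $\fc^-$. By \eqref{bc}, $\gamma\le\Tr(SRS^*)(p,p)$ on $\fc^+$. By \eqref{flux}, the right-hand side of \eqref{balance} is nonpositive. Hence $\gamma=0$.
\end{proof}

\subsection{Limits of mixed states.}
We pass to the variable $y=x/\eps$ and put
\[
D_\eps=\eps^{-1}\cO,\qquad G^\eps=h(A_{D_\eps}),\qquad r(y)=\eps^{-1}\delta(\eps y).
\]

\begin{lemma}\label{equi}
For $\phi\in C_0(\R^d\times\R)$ we have
\[
\eps^{d-1}\sum_{m\in\Z^d}\phi(\eps m,r(m))\to\int_{\partial\cO}\int_\R\phi(x,s)\,ds\,d\sigma(x).
\]
\end{lemma}

\begin{proof}
For $l\in\Z^d\setminus\{0\}$, the tangential gradient of $l\cdot x$ is nonzero almost everywhere on $\partial\cO$. So $e^{2\pi il\cdot x/\eps}\to0$ weakly in $L_2(\partial\cO)$. Consequently, for continuous $\Theta(x,y)$ periodic in $y$,
\[
\int_{\partial\cO}\Theta(x,x/\eps)\,d\sigma\to\int_{\partial\cO}\int_\Omega\Theta(x,y)\,dy\,d\sigma .
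\]
Choose $\theta\in C_0(\R)$ with $\int_{\R^{d-1}}\theta(|z|)\,dz=1$. Let $z^\perp$ denote the part of $z$ orthogonal to $n(x)$, and take
\[
\Theta(x,y)=\sum_m\phi\bigl(x,n(x)\cdot(m-y)\bigr)\,\theta\bigl(|(m-y)^\perp|\bigr).
\]
The mean of $\Theta$ over $\Omega$ is $\int\phi(x,s)\,ds$. On the left, $O(\eps^{1-d})$ indices $m$ contribute, and each contributes $\eps^{d-1}(\phi(\eps m,r(m))+o(1))$, uniformly in $m$.
\end{proof}

Let $\chi\in C_0^\infty(I)$, and let $\rho^\eps$ be $\chi$-states in $D_\eps$. The state at time $t$, seen from the site $m$, is
\[
\rho^\eps(t,m)=T_m\rho^\eps(t)T_m^*,\qquad\rho^\eps(t)=e^{-itG^\eps/\eps}\rho^\eps e^{itG^\eps/\eps}.
\]
All operator limits in the next lemma are weak.

\begin{lemma}\label{limit}
Suppose that $\eps^d\sum_ma(\eps m)\rho^\eps(0,m)\to\int_\cO a(x)[F_0(x,\cdot)]\,dx$ for $a\in C_0(\R^d)$. Then, along a subsequence, for all continuous compactly supported $\phi$,
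\begin{align}
\eps^d\sum_m\int\phi(t,\eps m)\rho^\eps(t,m)\,dt&\to\int\!\!\int_\cO\phi(t,x)[F(t,x,\cdot)]\,dx\,dt,\label{bulk}\\
\eps^{d-1}\sum_m\int\phi(t,\eps m,r(m))\rho^\eps(t,m)\,dt&\to\int\!\!\int_{\partial\cO}\int_\R\phi(t,x,s)\rho_s(t,x)\,ds\,d\sigma\,dt .\label{layer}
\end{align}
For almost every $(t,x)$, the family $\rho_s(t,x)$ is a stationary state for the normal $n(x)$. The field $F$ is transported, its initial value is $F_0$, and its boundary value at $(t,x)$ is the far field of $\rho_s(t,x)$.
\end{lemma}

\begin{proof}
\emph{Existence of the limits.} Take matrix elements between vectors of a countable dense set. The resulting scalar measures are dominated by multiples of measures that converge to $dt\,dx$ and, by Lemma~\ref{equi}, to $dt\,d\sigma\,ds$. So along a subsequence both limits exist and have operator densities between $0$ and $1$. The first density vanishes outside $\cO$.

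We have $T_l\rho^\eps(t,m)T_l^*=\rho^\eps(t,m+l)$, and $r(m+l)=r(m)+n(\eps m)\cdot l+O(\eps)$ near the boundary. Hence the first density is periodic and the second is covariant. Next,
\[
i\eps\,\partial_t\rho^\eps(t,m)=[h(A_{D_\eps-m}),\rho^\eps(t,m)],
\]
and the left-hand side contributes $O(\eps)$ when tested against a smooth $\phi$. By Lemma~\ref{mosco}, $h(A_{D_\eps-m})$ tends strongly to $G$ if $\eps m\to x\in\cO$. It tends to $G_s$, with normal $n(x)$, if $\eps m\to x\in\partial\cO$ and $r(m)\to s$. This holds along all such sequences, hence locally uniformly, and it holds for $\chi$ as well. So $\rho_s(t,x)$ is a stationary state, and the first density is a multiplier by $1^\circ$.

\emph{The transport equation.} Let $a\in C_0^\infty(\R\times\R^d)$, and let $b\in\cK$ be a multiplier with a smooth compactly supported symbol $b(p)$. Put $\varphi(t,y)=a(t,\eps y)\zeta(r(y)/L)$, where $L\ge1$ is fixed and $\eps$ is small. Integrating the derivative of $\eps^d\langle\rho^\eps(t),\varphi b\rangle$, we get
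\begin{equation}\label{heis}
\eps^d\langle\rho^\eps,\varphi(0)b\rangle+\int_0^\infty\Bigl(\eps^d\langle\rho^\eps(t),\partial_t\varphi\,b\rangle+\eps^{d-1}\langle\rho^\eps(t),i[G^\eps,\varphi b]\rangle\Bigr)dt=0 .
\end{equation}
Since $b$ commutes with $G$,
\[
[G^\eps,\varphi b]=[G,\varphi]b+[G^\eps-G,\varphi b].
\]
By Lemma~\ref{kernel}, the kernel of the last term has $L_1$-norm at most $C\int_{r>L}r^{-2}dy\le C\eps^{1-d}L^{-1}$. By Taylor's formula, the kernel of $i[G,\varphi]-\nabla\varphi\cdot\bv$ has $L_1$-norm at most $C\|\nabla^2\varphi\|_{L_1}\le C\eps^{1-d}L^{-1}$. With an error of the same size we may replace
\[
\nabla\varphi=\eps\,\zeta(r/L)\,\nabla_xa+L^{-1}\alpha(r/L)\,a\,n(\eps y)
\]
on each cell $m+\Omega$ by its value at $m$. The kernel of $\rho^\eps(t)$ is bounded, so these errors contribute $O(L^{-1})$ to \eqref{heis}.

For periodic $B\in\cK$ we have $\langle\rho^\eps(t),1_{m+\Omega}B\rangle=\langle\rho^\eps(t,m),1_\Omega B\rangle$. Let $\eps\to0$. By \eqref{layer}, the second part of $\nabla\varphi$ gives
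\[
\int_0^\infty\!\!\int_{\partial\cO}a\,\langle M_L\rho(t,x),1_\Omega(n\cdot\bv)b\rangle\,d\sigma\,dt .
\]
The other terms converge by \eqref{bulk} and the hypothesis, since the layer $|r|<2L$ contributes $O(\eps L)$ to them. Now let $L\to\infty$, and apply Lemma~\ref{far} and \eqref{tpv}. Since $b$ is arbitrary, for almost every $p$ we obtain
\[
\int_\cO a(0,x)F_0\,dx+\int_0^\infty\!\!\int_\cO(\partial_ta+v\cdot\nabla a)F\,dx\,dt+\int_0^\infty\!\!\int_{\partial\cO}a\,F^\partial\,n\cdot v\,d\sigma\,dt=0,
\]
where $F^\partial(t,x,\cdot)$ is the far field of $\rho_s(t,x)$. Along almost every line parallel to $(1,v)$, this identity says that $F$ is constant on each flight, with end values $F_0$ and $F^\partial$.
\end{proof}

\section{Main results of the paper}

Let $u_\eps^p$ be the solution of one of the equations \eqref{eqs} with initial data \eqref{data}, extended by zero outside $\cO$. The function $h$ is chosen accordingly.

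\begin{thrm}\label{main}
Suppose that Conditions~\textup{\ref{condA}} and~\textup{\ref{condO}} hold. Let $f\in L_2(\cO)$, $a\in C(\overline\cO)$ and $l\in\Z^d$. Put
\begin{align*}
O_\eps(t,p)&=\int_\cO a(x)\,u_\eps^p(x+\eps l,t)\,\overline{u_\eps^p(x,t)}\,dx,\\
O(t,p)&=\int_\cO|f(x)|^2\,\mathbb E_{x,p}\bigl[a(X_t)e^{il\cdot k_t}\bigr]dx .
\end{align*}
Then for every $t\ge0$
\[
\lim_{\eps\to0}\int_\fB|O_\eps(t,p)-O(t,p)|\,dp=0 .
\]
\end{thrm}

The case $l=0$ is \eqref{intro_main}. Lemma~\ref{limit} and \eqref{inout} do not yet give the boundary condition \eqref{bc}, because the matrix $\rho^-$ might have off-diagonal entries. These describe interference between incoming waves. Steps 3 and 4 below show that they vanish.

\begin{proof}
\emph{Step 1. Reductions.} The waves $e_p$ are uniformly bounded, the evolution is unitary, and $\fB$ has finite measure. So we may assume that $f\in C_0^\infty(\cO)$ and $|f|\le1$, and we may integrate only over a compact set $K\subset\fB$. Choose $\chi_0,\chi\in C_0^\infty(I)$ with values in $[0,1]$, such that $\chi_0(\lambda)=1$ on $K$ and $\chi=1$ on $\operatorname{supp}\chi_0$. Put $f_\eps(y)=f(\eps y)$, $a_\eps(y)=a(\eps y)$ and
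\[
U^p(t)=e^{-itG^\eps/\eps}\chi_0(A_{D_\eps})(f_\eps e_p),\qquad p\in K .
\]
We have $\chi_0(A)e_p=e_p$. By Lemma~\ref{kernel}, the norms of $[\chi_0(A),f_\eps]e_p$ and $(\chi_0(A_{D_\eps})-\chi_0(A))f_\eps e_p$ are $O(\eps^{1-d/2})$. On the spectral subspace for $I$, the group $e^{-itG^\eps/\eps}$ is the rescaled evolution \eqref{eqs}. Hence $\|u_\eps^p(\cdot,t)-U^p(t)(\cdot/\eps)\|_{L_2}=O(\eps)$ uniformly in $t$ and $p$, and we may redefine
\[
O_\eps(t,p)=\eps^d\bigl(a_\eps T_lU^p(t),U^p(t)\bigr).
\]

Let $\beta_\eps\colon K\to[0,1]$ be arbitrary measurable functions, extended by zero to $\fB$. Put
\begin{equation}\label{ens}
\rho^\eps=\int_K\beta_\eps(p)\,(\,\cdot\,,U^p(0))\,U^p(0)\,dp=\chi_0(A_{D_\eps})\,f_\eps\,[\beta_\eps P_{e_p}]\,\overline{f_\eps}\,\chi_0(A_{D_\eps}).
\end{equation}
The second expression shows that $\rho^\eps$ is a $\chi$-state. Taking $\beta_\eps=1$ on $K$ and using Lemma~\ref{kernel}, we get
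\[
\eps^d\int_K\|a_\eps U^p(t)\|^2dp\le C\|a\|^2_{L_2(\cO)}.
\]
So the norm of $O_\eps(t,\cdot)$ in $L_1(K)$ is at most $C\|a\|_{L_2(\cO)}$. The same holds for $O$, since the density in Lemma~\ref{billiard} is bounded. We may therefore assume that $a\in C_0^\infty(\cO)$.

It suffices to prove, for every choice of $\beta_\eps$, that
\begin{equation}\label{goal}
\int_K\beta_\eps(p)\bigl(O_\eps(t,p)-O(t,p)\bigr)dp\to0 .
\end{equation}
Indeed, one can then take for $\beta_\eps$ the indicators of the sets where the real or imaginary part of $O_\eps-O$ has a given sign. It is enough to prove \eqref{goal} along a subsequence of any given sequence. So we assume that $\beta_\eps\to\beta$ weakly in $L_2(K)$.

\emph{Step 2. Labelling by the initial quasimomentum.} Let $Q$ run over the countable algebra of finite unions of half-open dyadic cubes of $\mathbb T$. Define $\rho^{\eps,Q}$ by \eqref{ens} with $\beta_\eps$ replaced by $\beta_\eps1_Q(k)$. For $\psi\in L_2(\R^d)$ and $\eps m\to x$, Lemma~\ref{kernel} gives
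\[
\overline{f(\eps m+\eps\,\cdot)}\,\chi_0(A_{D_\eps-m})\psi\to\overline{f(x)}\,\chi_0(A)\psi .
\]
Hence the hypothesis of Lemma~\ref{limit} holds with
\begin{equation}\label{init}
F_0^Q(x,p)=|f(x)|^2\beta(p)1_Q(k)P_{e_p}.
\end{equation}
Along one subsequence we obtain limits $F^Q$ and $\rho_s^Q(t,x)$ for all $Q$. They are nonnegative and finitely additive in $Q$. Put $F=F^{\mathbb T}$.

Let $\fZ$ be the compact space of nested sequences of dyadic cubes, one from each generation. The torus embeds in $\fZ$, and the sets $Q$ correspond to the open-and-closed subsets of $\fZ$. By compactness, every finite nonnegative additive function of $Q$ extends uniquely to a Borel measure on $\fZ$. So for almost every $(t,x,p)$ we have a measure $\nu_{t,x,p}$ with
\[
\nu_{t,x,p}(Q)=\Tr F^Q(t,x,p).
\]
It is constant along flights. By \eqref{init}, $\nu_{0,x,p}$ is concentrated at the point $k$.

Now let $x\in\partial\cO$, and let $\fc$ be a class at $x$. For almost all $(t,x,\fc)$, the matrices $(\rho^Q(t,x))^-$ on $\fc^-$ extend in the same way to an operator-valued Borel measure $R(Z)$ on $\fZ$, with $0\le R(Z)\le1$. By Lemma~\ref{limit} and \eqref{inout},
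\begin{equation}\label{labels}
\nu_{t,x,p}(Z)=\begin{cases}\Tr R(Z)(p,p),&p\in\fc^-,\\ \Tr\bigl(SR(Z)S^*\bigr)(p,p),&p\in\fc^+ .\end{cases}
\end{equation}
This holds first for all $Z=Q$, and hence for all Borel sets $Z$ at once.

\emph{Step 3. Labels travel along trajectories.} Start from $(x,p)$ and follow the flight backwards to the boundary. Pass to any point of $\fc^-$ in the class of $p$ there, follow its flight backwards, and so on. Let $\cN(x,p)\subset\fZ$ be the set of all quasimomenta met in this way, including $k$ itself. This set is countable, can be enumerated by measurable functions, and depends only on the flight. For $x\in\partial\cO$ put $\cN(x,\fc)=\bigcup_{p\in\fc^-}\cN(x,p)$. Then
\begin{equation}\label{incl}
\cN(x,p)\subset\cN(x,\fc)\subset\cN(x,p'),\qquad p\in\fc^-,\quad p'\in\fc^+ .
\end{equation}
We claim that
\begin{equation}\label{conc}
\gamma(t,x,p):=\nu_{t,x,p}\bigl(\fZ\setminus\cN(x,p)\bigr)=0\quad\text{almost everywhere.}
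\end{equation}
The field $\gamma$ is nonnegative and transported, and it vanishes at $t=0$. Put $R'=R(\fZ\setminus\cN(x,\fc))$. This is a bounded measurable nonnegative matrix. By \eqref{labels} and \eqref{incl},
\[
\gamma\ge\Tr R'(p,p)\ \text{ on }\fc^-,\qquad\gamma\le\Tr(SR'S^*)(p,p)\ \text{ on }\fc^+ .
\]
Hence $\int_\fB\gamma\,n\cdot v\,dp\le0$ by \eqref{flux}. Now \eqref{balance} gives \eqref{conc}, and so the boundary values of $\gamma$ vanish as well.

\emph{Step 4. Absence of interference.} Let $x\in\partial\cO$, and let $p\ne p'$ belong to $\fc^-$. Suppose that $\cN(x,p)$ and $\cN(x,p')$ intersect. Energy is conserved, so two backward trajectories, issued from $(x,p)$ and $(x,p')$, reach the same point of $\fB$. Joined at $x$, they form a closed broken line in which the pair $(x,p')$ occurs. By Condition~\ref{condO}(b), for almost all $x$ and $\fc$ the sets $\cN(x,p)$, $p\in\fc^-$, are therefore pairwise disjoint.

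Take $Z=\cN(x,p)$. By \eqref{conc} and \eqref{labels},
\[
R(Z)(p',p')=0,\qquad R(\fZ\setminus Z)(p,p)=0 .
\]
If a diagonal block of a nonnegative matrix vanishes, then so do its row and its column. Hence the $(p,p')$ entries of both $R(Z)$ and $R(\fZ\setminus Z)$ vanish. Thus the incoming matrix $R(\fZ)=(\rho^{\mathbb T}(t,x))^-$ is diagonal. By Lemma~\ref{limit} and \eqref{inout}, the field $F$ satisfies \eqref{bc}. By Lemma~\ref{billiard}, it is the weighted density of the random billiard with $w=|f|^2\beta$.

\emph{Step 5. Conclusion.} Put $\omega_\eps(t)=\int_K\beta_\eps O_\eps(t,p)\,dp$. Since $a$ is supported inside $\cO$, Lemma~\ref{kernel} gives
\[
\omega_\eps(t)=\eps^d\Tr\bigl(a_\eps T_l\,\rho^\eps(t)\bigr)=\eps^d\sum_ma(\eps m)\langle\rho^\eps(t,m),1_\Omega T_l\chi(A)\rangle+O(\eps).
\]
By \eqref{bulk}, \eqref{tpv} and Step 4, the functions $\omega_\eps$ converge, as distributions on $(0,\infty)$, to
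\[
\omega(t)=\iint a(x)e^{il\cdot k}\Tr F(t,x,p)\,dx\,dp=\int_K\beta(p)O(t,p)\,dp .
\]
The function $\omega$ is continuous, since $a$ vanishes where $k_t$ jumps. By Lemma~\ref{kernel}, $\|[G^\eps,a_\eps T_l]\|=O(\eps)$, so the $\omega_\eps$ are uniformly Lipschitz. Hence $\omega_\eps(t)\to\omega(t)$ for every $t\ge0$. Since also $\int_K\beta_\eps O(t,p)\,dp\to\omega(t)$, we obtain \eqref{goal}.
\end{proof}

\section{Concluding remarks}

\subsection{}
Let $g=\mathbf 1$, and let $V$ be any bounded periodic potential. Exhaust $(0,\infty)$ by countably many intervals $I$. Then Remark~\ref{examples} and Theorems~\ref{generic} and~\ref{main} show that, in almost every domain $\cO_c$, the random billiard describes the limit at all energies and all times.

\subsection{}
The transition probabilities can be read off from the scattering of wave packets. Apply \eqref{mean} to $S_s^*[1_Z]S_s$, where $Z\subset\fB^+$ is a Borel set. For $\psi\in L_2(\fB^-)$ this gives
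\[
\lim_{L\to\infty}\int L^{-1}\alpha(s/L)\,\|1_ZS_s\psi\|^2ds=\int_{\fB^-}\sum_{p'\in Z,\ p'\sim p}\|S(p',p)\psi(p)\|^2dp .
\]
For the Laplacian the jump \eqref{jump} is the mirror reflection. For another example, let $d=2$, and let $A$ be the Laplacian written in the coordinates $y$, where $z=(y_1,y_2+\phi(y_1))$ and $\phi$ is a periodic Lipschitz function. In the variables $z$, the half-plane is bounded by a periodic curve. The probabilities \eqref{jump} are then the efficiencies of the diffraction orders of this grating.

\subsection{}
Theorem~\ref{main} gives no rate of convergence and no statement about an individual quasimomentum. We expect that error estimates of the kind proved in \cite{D1} would need quantitative information on the half-space problem, where small denominators appear. Condition~\ref{condO}(b) is verified here for almost every domain, but not for any particular one. It is an analogue of the assumption that periodic billiard orbits have measure zero, and it is used only in Step 4.

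\end{document}
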